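\documentclass[prd,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,mathrsfs,bm}

\begin{document}

\title{Sharp energy bound for magnetic monopoles and dyons\\
in pure $SU(2)$ Yang--Mills theory with a gauge-invariant mass}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper, we determine the infimum of the classical energy of the $SU(2)$ Yang--Mills theory with a gauge-invariant mass term in every sector of magnetic charge $N$ and electric charge $Q$, without any ansatz.
We prove that the energy is at least $|N|$ times the mass of the spherically symmetric Yang--Mills monopole, which is between $1.770$ and $1.790$ times the Bogomol'nyi value.
This bound is optimal for every $N$, and the spherically symmetric monopole and antimonopole are the only nontrivial configurations which attain it.
Thus the monopole is the unique absolute minimum of the energy in its topological class, and monopoles form no bound state.
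We obtain the corresponding optimal bound for all $Q$, and show that the dyon is the unique ground state of its sector up to a finite critical charge, beyond which no ground state exists.
The proof combines a position-dependent completion of squares with a growing family of balls around the singularities of the color field.
\end{abstract}

\maketitle

\section{Introduction}

The dual superconductor picture \cite{dual} attributes quark confinement to magnetic monopoles.
A semiclassical treatment of this picture, such as Polyakov's in three dimensions \cite{Polyakov}, starts from the configurations of least action with a given magnetic charge.
One therefore has to know that a monopole exists, and also that nothing with the same charge lies below it.

Nishino, Matsudo, Warschinke and Kondo \cite{NMWK} addressed the first point in the \textit{massive Yang--Mills theory}, whose gauge-invariant mass term \cite{Kondo2016} comes from an adjoint scalar field of fixed length.
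They imposed spherical symmetry and solved the resulting equation numerically, obtaining the \textit{Yang--Mills monopole}.
Nishino and Kondo \cite{NK} constructed the \textit{Yang--Mills dyon} in the same way.
The profiles are those of the 't Hooft--Polyakov monopole \cite{tHP} and the Julia--Zee dyon \cite{JZ} at infinite scalar coupling, $\lambda=\infty$.
The monopole mass in this limit is numerically $1.787$ in units of $4\pi v/g$ \cite{BM,FOR,KKT}.

Much is known within the symmetric ansatz, including existence theorems in the Georgi--Glashow model \cite{TFS,SW} and, recently, the resurgent structure of the profiles \cite{resurgence}.
Less is known outside it.
Small fluctuations of the 't Hooft--Polyakov monopole were studied numerically in \cite{Baacke}.
Like monopoles repel at large separation \cite{GJPW}, and the numerical axially symmetric solution with $N=2$ has energy $2.293$ per unit charge at $\lambda=\infty$ \cite{KKT}.
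For arbitrary configurations, the best bound known to us is the Bogomol'nyi bound \cite{BPS,CPNS}, which reads $H\ge\sqrt{N^2+Q^2}$ in the same units.
It proves absolute minimality at $\lambda=0$, but in the massive Yang--Mills theory it accounts for only $56\%$ of the monopole mass.
Absolute minimality of symmetric solutions has recently been proved for Ginzburg--Landau vortices without \cite{GL} and with \cite{magneticGL} an Abelian gauge field.
We are not aware of such a result for a non-Abelian monopole away from $\lambda=0$.

In this paper we replace the Bogomol'nyi bound by the optimal one in every charge sector of the massive Yang--Mills theory, and we find all the configurations which attain it.
The color field is allowed to have any number of singularities, even infinitely many.

The argument has two ingredients.
The first is a completion of squares in the manner of \cite{BPS,CPNS}, but with coefficients that depend on the radius and are taken from the symmetric solution.
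It leaves over a positive fraction of the mass term, which we estimate by the degree of the color field as Brezis, Coron and Lieb did for harmonic maps \cite{BCL}.
(A different connection between monopoles and \cite{BCL}, in a model with a gauge-breaking mass term, is found in \cite{Riviere}.)
The second is the ball construction of Jerrard \cite{Jerrard} and Sandier \cite{Sandier}.
That method ordinarily gives the energy of vortices up to a bounded error.
Here we show that it can be run with no loss at all.

The plan of the paper is the following.
In section II, we define the energy and the charges, and state the result.
In section III, we derive the properties of the symmetric solution which we need.
In section IV, we prove the lower bound.
In section V, we identify the cases of equality and show that the bound is optimal.
The final section contains the conclusion.
In Appendix A, we prove the existence of the profile functions.
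In Appendix B, we estimate the monopole mass in closed form.

\section{The massive Yang--Mills theory and its charge sectors}

\subsection{The Energy and the Charges}

We consider the Lagrangian density \cite{Kondo2016,NMWK}
\begin{equation}
\mathscr L=-\frac14\mathscr F_{\mu\nu}\cdot\mathscr F^{\mu\nu}+\frac12M_{\mathscr X}^2\,\mathscr X_\mu\cdot\mathscr X^\mu,\qquad
g\mathscr X_\mu=\bm n\times\mathscr D_\mu[\mathscr A]\bm n,\qquad M_{\mathscr X}=gv,
\end{equation}
where the color field $\bm n$ is a unit isovector.
We measure lengths in units of $1/M_{\mathscr X}$, energies in units of $4\pi M_{\mathscr X}/g^2$, and charges in units of $4\pi/g$.
For the rescaled potential $A_j$ we write
\begin{equation}
D_j=\partial_j-A_j\times,\qquad
B_i=\frac12\epsilon_{ijk}\left(\partial_jA_k-\partial_kA_j-A_j\times A_k\right),\qquad X_j=\bm n\times D_j\bm n .
\end{equation}
Volume and surface integrals always include the factor $1/4\pi$, and $\|\cdot\|$ is the corresponding $L^1$ norm.
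Thus $\oint1=r^2$ on a sphere of radius $r$.

Let $E_j$ be the chromo-electric field.
The Gauss law identifies $D_jE_j$ with $X_0$ up to a sign, so that the energy and the remaining constraint are
\begin{equation}
H=\int h,\qquad h=\frac12\left(|B|^2+|E|^2+|D\bm n|^2+|D_jE_j|^2\right),\qquad \bm n\cdot D_jE_j=0 .
\label{H}
\end{equation}
By a \textit{configuration} we mean any $A\in W^{1,2}_{\rm loc}$, $\bm n\in W^{1,2}_{\rm loc}(\mathbb R^3;S^2)$ and $E\in L^2$ which satisfy this constraint and have $H<\infty$.
No symmetry, field equation or boundary condition is assumed.
In particular, the class includes the finite-energy fields obeying the reduction condition of \cite{NMWK}.

We decompose $B_j=b_j\bm n+B_j^\perp$ and $E_j=e_j\bm n+E_j^\perp$ along and orthogonal to $\bm n$.
The Bianchi identity and the constraint give, in the sense of distributions,
\begin{equation}
\nabla\cdot b=\rho_m:=B_j\cdot D_j\bm n,\qquad \nabla\cdot e=\rho_e:=E_j\cdot D_j\bm n .
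\label{div}
\end{equation}
(The product rule is justified by mollifying $\bm n$.)
Both densities are integrable.
We denote by $H(U)$, $N(U)$ and $Q(U)$ the integrals of $h$, $\rho_m$ and $\rho_e$ over a set $U$, and by $N$ and $Q$ the total charges.
We shall see that $N$ is an integer.
The reflections $\bm n\to-\bm n$ and $E\to-E$ preserve $H$, and send $(N,Q)$ to $(-N,-Q)$ and $(N,-Q)$ respectively.

\subsection{The Main Result}

The spherically symmetric configurations of \cite{NMWK,NK} are
\begin{equation}
\bm n=\hat x,\qquad A_j=(1-f(r))\,\bm n\times\partial_j\bm n,\qquad E_j=D_j\bigl(a(r)\bm n\bigr),
\label{ansatz}
\end{equation}
where $r=|x|$, $\hat x=x/r$, and
\begin{equation}
f''=\frac{f^3-f}{r^2}+(1-a^2)f,\qquad (r^2a')'=2f^2a,\qquad f(0)=1,\quad f(\infty)=0,\quad a(\infty)=\mu .
\label{ode}
\end{equation}
In Appendix A we construct, for every $0\le\mu\le1$, a finite-energy solution with $f\ge0$ and $0\le a\le\mu$.
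It has $N=1$.
We denote its energy by $M(\mu)$ and its electric charge by $q(\mu)$, and set
\begin{equation}
\Gamma(\mu):=M(\mu)-\mu\,q(\mu),\qquad M_0:=M(0),\qquad q_*:=q(1).
\end{equation}
The solution with $\mu=0$ is the Yang--Mills monopole.
Our result consists of three statements.

\medskip\noindent
\textbf{(I)} \textit{Every configuration satisfies}
\begin{equation}
H\ \ge\ |N|\,\Gamma(\mu)+\mu\,|Q|\qquad\text{\it for all }0\le\mu\le1 .
\label{bound}
\end{equation}
\textit{In particular $H\ge M_0|N|$, where $1.770<M_0<1.790$.}

\medskip\noindent
\textbf{(II)} \textit{Equality holds in (\ref{bound}) if and only if either $H=0$, or the configuration is the solution (\ref{ansatz}) with the same $\mu$, up to a translation, a gauge transformation and the two reflections.}

\medskip\noindent
\textbf{(III)} \textit{The function $q(\mu)$ increases continuously and strictly from $0$ to $q_*<2.72$. The infimum of the energy in the sector $(N,Q)$ is}
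\begin{equation}
\inf H=\begin{cases}
|N|\,M(\mu) & \text{\it if }\ |Q|=|N|\,q(\mu),\\
|N|\,M(1)+|Q|-|N|\,q_* & \text{\it if }\ |Q|\ge|N|\,q_* .
\end{cases}
\label{inf}
\end{equation}
\textit{It is attained if and only if $N=Q=0$, or $|N|=1$ and $|Q|\le q_*$.}

\section{Behavior of the profile functions}

We fix $\mu\in[0,1]$ and study the solution of (\ref{ode}) through the quantities
\begin{equation}
m:=1-f^2,\qquad \eta:=r^2a',\qquad p:=-\frac{f'}{f},\qquad w:=1-p^2-a^2 .
\end{equation}
The fields of (\ref{ansatz}) are then
\begin{equation}
D_j\bm n=f\,\partial_j\bm n,\qquad B_j=\frac{m}{r^2}\hat x_j\bm n+pD_j\bm n,\qquad E_j=\frac{\eta}{r^2}\hat x_j\bm n+aD_j\bm n,\qquad D_jE_j=0,
\end{equation}
so that $m(r)$ and $\eta(r)$ are the charges inside the radius $r$, and
\begin{equation}
M(\mu)=\int_0^\infty dr\left[f'^2+(1+a^2)f^2+\frac{m^2+\eta^2}{2r^2}\right].
\label{M}
\end{equation}
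We show that, for all $r>0$,
\begin{equation}
0<m<1,\qquad p\ge0,\qquad 0<w\le1 .
\label{signs}
\end{equation}

First, a zero of $f\ge0$ would be a double zero, which is excluded by uniqueness for (\ref{ode}). Hence $f>0$.
For the same reason $a>0$ if $\mu>0$.
Finiteness of (\ref{M}) requires $\eta(0)=0$, so $\eta=\int_0^r2f^2a\,dr$.
Therefore $a$ is nondecreasing, strictly so if $\mu>0$, and $a<1$.
At an interior maximum with $f\ge1$ we would have $f''>0$. Hence $f<1$.

Next, the function $r(1-a)$ is positive and has second derivative $-\eta'/r\le0$, so it is nondecreasing.
Consequently $r^2(1-a^2)$ is increasing.
If $f'>0$ somewhere, $f$ has a local minimum at $r_1$ and a higher local maximum at $r_2>r_1$.
The signs of $f''$ at these points give
\begin{equation}
r_1^2\bigl(1-a^2(r_1)\bigr)\ge m(r_1)>m(r_2)\ge r_2^2\bigl(1-a^2(r_2)\bigr),
\end{equation}
which is a contradiction. Hence $p\ge0$.
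Since $f$ is analytic and not constant, $p>0$ except at isolated points.

Finally, $p$ obeys the Riccati equation
\begin{equation}
p'=\frac{m}{r^2}-w .
\label{riccati}
\end{equation}
Suppose $w(r_0)\le0$, and put $p_0=p(r_0)>0$.
For $r\ge r_0$ we have $1-a^2\le p_0^2$, and so $p'>p^2-p_0^2$.
Then $p$ rises above $p_0$ and diverges at a finite radius, contradicting $f>0$.
This proves (\ref{signs}).

We also introduce
\begin{equation}
\alpha(r):=\int_0^r ds\left[w(s)-\frac{m^2(s)+\eta^2(s)}{2s^2}\right].
\label{alpha}
\end{equation}
By (\ref{riccati}), $m'=2pf^2$ and $\eta'=2af^2$, the derivative of $pm+a\eta+\alpha$ is the integrand of (\ref{M}).
This combination vanishes at $r=0$, and $p$ is bounded. Therefore
\begin{equation}
p(r)+\alpha(r)\to\Gamma(\mu)\qquad(r\to\infty).
\label{limit}
\end{equation}

\section{Lower bound on the energy}

From now on $(A,\bm n,E)$ is an arbitrary configuration, while $f,a,m,\eta,p,w,\alpha$ continue to denote the fixed functions of section III.

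\subsection{The Magnetic Current}

We define
\begin{equation}
\Omega_i:=\frac12\epsilon_{ijk}\,\bm n\cdot(D_j\bm n\times D_k\bm n),\qquad
J_i[\bm n]:=\frac12\epsilon_{ijk}\,\bm n\cdot(\partial_j\bm n\times\partial_k\bm n).
\end{equation}
They satisfy 't Hooft's identity \cite{tHP} and a pointwise inequality for every unit vector $\nu$:
\begin{equation}
b+\Omega=\nabla\times(\bm n\cdot A)+J[\bm n],\qquad |\Omega\cdot\nu|\le\frac12|D\bm n|^2 .
\label{thooft}
\end{equation}
In particular $\Omega\in L^1$.

We use two published facts.
On a ball in $\mathbb R^3$, the maps into $S^2$ which are smooth except at finitely many points are strongly dense among the $W^{1,2}$ maps into $S^2$ \cite{BZ}.
For such a map $\tilde{\bm n}$ one has $\nabla\cdot J[\tilde{\bm n}]=4\pi\sum_zd_z\delta_z$, where $d_z\in\mathbb Z$ is the degree at the singular point $z$ \cite{BCL}.

These facts imply that, for every $0<\delta<1$, there are a finite set $Z$, integers $d_z$, a function $y$ and a vector field $Y$ such that
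\begin{equation}
\rho_m+\nabla\cdot\Omega=4\pi\sum_{z\in Z}d_z\delta_z+y+\nabla\cdot Y\quad\text{on }\mathbb R^3,\qquad \|y\|+\|Y\|\le\delta .
\label{current}
\end{equation}
To see this, choose $R$ with $\int_{|x|>R}(|\rho_m|+|\Omega|)\le\delta/5$.
On $|x|<R+1$ choose $\tilde{\bm n}$ as above with $\|J[\tilde{\bm n}]-J[\bm n]\|\le\delta/5$, and put $\tilde\Omega=\Omega+J[\tilde{\bm n}]-J[\bm n]$.
By (\ref{div}) and (\ref{thooft}), $\rho_m+\nabla\cdot\tilde\Omega=4\pi\sum d_z\delta_z$ in this ball.
The integral of $|\tilde\Omega|$ over $R<|x|<R+1$ is at most $2\delta/5$.
Hence there is a closed interval $I\subset(R,R+1)$, containing none of the finitely many radii $|z|$, with $\int_{|x|\in I}|\tilde\Omega|\le\delta|I|/2$.
Let $\chi(|x|)$ be $1$ below $I$, $0$ above $I$, and linear on $I$.
Then (\ref{current}) holds with $Z$ the set of singular points where $\chi=1$, and
\begin{equation}
Y=\Omega-\chi\tilde\Omega,\qquad y=(1-\chi)\rho_m+\nabla\chi\cdot\tilde\Omega .
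\end{equation}

Integrating (\ref{current}) over $\mathbb R^3$ gives $|N-\sum d_z|\le\delta$.
Since $\delta$ is arbitrary, $N$ is an integer, and $\sum d_z=N$.
For a ball $U$ with outward normal $\nu$, put $d(U)=\sum_{z\in Z\cap U}d_z$.
For every center and almost every radius, (\ref{div}) and (\ref{current}) give
\begin{equation}
N(U)=\oint_{\partial U}b\cdot\nu,\qquad Q(U)=\oint_{\partial U}e\cdot\nu,\qquad
\Bigl|N(U)+\oint_{\partial U}\Omega\cdot\nu-d(U)\Bigr|\le{\rm err}(U):=\delta+\oint_{\partial U}|Y| .
\label{flux}
\end{equation}

\subsection{The Growing Balls}

Let $N\ne0$ and $S>0$.
We construct, for $0<\sigma\le S$, a finite family $\mathcal U(\sigma)$ of closed balls with disjoint interiors.
We write the radius of each ball as $\kappa\sigma$, and call $\kappa>0$ its \textit{weight}.
The families have the following properties.
\begin{enumerate}
\item[(a)] As $\sigma$ increases the centers and the weights are constant, except at finitely many values of $\sigma$.
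At these values some groups of balls merge: each group is replaced by one ball which contains it, and whose weight is the sum of the weights.
\item[(b)] The sum of all the weights is $|N|$.
\item[(c)] At the other values of $\sigma$, each ball has $|d(U)|\ge\kappa$, and hence also $|d(U)|\ge1$.
\end{enumerate}

We start from Jerrard's process \cite{Jerrard}.
At each stage $s\ge0$ it gives disjoint closed balls which cover $Z$ and whose radii satisfy $r(U)\ge s|d(U)|$.
At $s=0$ these are the points of $Z$.
A ball with $d(U)\ne0$ and $r(U)=s|d(U)|$ grows about its center so as to keep this equality, and the other balls wait.
Two balls which meet are replaced by a ball containing both whose radius is the sum of their radii, and this is repeated until the balls are disjoint.
The inequality survives a merger because $d$ is additive.
There are finitely many mergers, and between them each ball starts to grow at most once.
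The total radius is continuous in $s$ and at least $s|N|$.
It therefore equals $S|N|$ at some stage $s_*\le S$.

We now change the timing of this process.
We claim that each ball $U$ of positive radius at stage $s$ has a \textit{history} $\mathcal U_U(t)$, $0<t\le1$.
This is a family of balls in $U$ with disjoint interiors and total radius $t\,r(U)$, with $\mathcal U_U(1)=\{U\}$.
It evolves in $t$ as in (a), and outside the merger times its members $U'$ satisfy
\begin{equation}
r(U')\le t\,s\,|d(U')| .
\label{history}
\end{equation}
The claim follows by induction along the process.
A ball growing from a point has the concentric balls as its history.
A waiting ball keeps its history, since (\ref{history}) only becomes weaker as $s$ increases.
A merged ball takes, for $t<1$, the union of the histories of its constituents.
If $U$ grows by a factor $\Lambda$ between the stages $s$ and $\Lambda s$, we take the concentric ball of radius $t\Lambda r(U)$ for $t\ge1/\Lambda$, and $\mathcal U_U(\Lambda t)$ for $t<1/\Lambda$.
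In both ranges (\ref{history}) holds with $s$ replaced by $\Lambda s$.

Finally, let $\mathcal U(\sigma)$ be the union of the $\mathcal U_U(\sigma/S)$ over the balls at stage $s_*$.
Its total radius is $\sigma|N|$, and (\ref{history}) gives $r(U')\le\sigma|d(U')|$.
This proves (a)--(c).

\subsection{The Energy inside the Balls}

We evaluate $p,a,w,m,\eta,\alpha$ at the argument $\sigma$.
For any signs $\varsigma,\varsigma'=\pm1$, we have the identity
\begin{align}
h-\varsigma p\rho_m-\varsigma'a\rho_e&=\frac12\left(|b|^2+|e|^2\right)+\frac w2|D\bm n|^2+\mathcal R,
\label{square}\\
\mathcal R&:=\frac12\left(|B^\perp-\varsigma pD\bm n|^2+|E^\perp-\varsigma'aD\bm n|^2+|D_jE_j|^2\right).\nonumber
\end{align}
By (\ref{signs}) it follows that $h\ge p|\rho_m|+a|\rho_e|$.
Hence the set function
\begin{equation}
L_\sigma(U):=H(U)-p(\sigma)|N(U)|-a(\sigma)|Q(U)|
\end{equation}
is superadditive: if $U_i$ are balls in $U$ with disjoint interiors, then
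\begin{equation}
L_\sigma(U)\ge\sum_iL_\sigma(U_i).
\label{super}
\end{equation}

Consider a ball $U$ of fixed center and radius $\kappa\sigma$, and put
\begin{equation}
\psi:=\frac{|N(U)|}{\kappa},\qquad \xi:=\frac{|Q(U)|}{\kappa},\qquad G:=\oint_{\partial U}\frac12|D\bm n|^2 .
\end{equation}
The function $L_\sigma(U)$ is locally absolutely continuous in $\sigma$.
With $\varsigma$ and $\varsigma'$ the signs of $N(U)$ and $Q(U)$, we have for almost every $\sigma$
\begin{equation}
\frac1\kappa\frac{d}{d\sigma}\bigl[L_\sigma(U)-\kappa\alpha\bigr]
=\oint_{\partial U}\left(h-\varsigma p\rho_m-\varsigma'a\rho_e\right)-p'\psi-a'\xi-\alpha' .
\end{equation}
(Where a charge vanishes its derivative vanishes almost everywhere, and either sign may be used.)
The Cauchy--Schwarz inequality and (\ref{flux}) give
\begin{equation}
\oint_{\partial U}|b|^2\ge\frac{\psi^2}{\sigma^2},\qquad \oint_{\partial U}|e|^2\ge\frac{\xi^2}{\sigma^2}.
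\label{CS}
\end{equation}
Inserting (\ref{square}), (\ref{riccati}), (\ref{alpha}) and $a'=\eta/\sigma^2$, we obtain the central inequality
\begin{equation}
\frac1\kappa\frac{d}{d\sigma}\bigl[L_\sigma(U)-\kappa\alpha\bigr]
\ \ge\ \frac{(\psi-m)^2+(\xi-\eta)^2}{2\sigma^2}+w\,(G+\psi-1)+\oint_{\partial U}\mathcal R .
\label{key}
\end{equation}

Now let $U\in\mathcal U(\sigma)$, and write $d=|d(U)|\ge\max(1,\kappa)$.
By (\ref{thooft}) and (\ref{flux}),
\begin{equation}
G+{\rm err}(U)\ge\max(d-\kappa\psi,\,0).
\label{G}
\end{equation}
Hence $G+{\rm err}(U)+\psi-1\ge0$.
This is clear for $\psi\ge1$, while for $\psi<1$ it follows from
\begin{equation}
d-\kappa\psi+\psi-1=(d-1)(1-\psi)+(d-\kappa)\psi .
\label{slack}
\end{equation}
For section V we need a little more.
Put $\theta=\frac12\min(m,1-m)>0$.
If $|\psi-m|\ge\theta$, the first term on the right of (\ref{key}) is at least $\theta^2/2\sigma^2$.
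Otherwise $\psi$ and $1-\psi$ are both at least $\theta$, and (\ref{slack}) is at least $\theta|\kappa-1|$.
In either case the right-hand side of (\ref{key}) is at least
\begin{equation}
c(\sigma)\min(1,|\kappa-1|)-{\rm err}(U),\qquad c(\sigma):=\min\left(\frac{\theta^2}{2\sigma^2},\,w\theta\right)>0 .
\end{equation}

We multiply by $\kappa$, sum over the balls, and integrate over $0<\sigma<S$.
The sum of the $L_\sigma(U)$ tends to zero as $\sigma\to0$.
By (\ref{super}) it does not decrease at a merger, and at $\sigma=S$ it is at most $L_S(\mathbb R^3)$.
The shells swept out by the spheres are disjoint, so the errors add up to at most $\delta|N|S+\|Y\|$.
Using (b), we arrive at
\begin{equation}
H-|N|\bigl(p(S)+\alpha(S)\bigr)-a(S)|Q|\ \ge\ \int_0^Sd\sigma\,c(\sigma)T(\sigma)-\delta\,(1+|N|S),
\label{master}
\end{equation}
where
\begin{equation}
T(\sigma):=\sum_{U\in\mathcal U(\sigma)}\kappa\min(1,|\kappa-1|)\ge0 .
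\end{equation}
Letting $\delta\to0$ and then $S\to\infty$, and using (\ref{limit}), we obtain (\ref{bound}) for $N\ne0$.

For $N=0$, the bound follows from $h\ge|\rho_e|+\frac12|e|^2$.
Together with Appendix B, this proves (I).
Equality for $N=0$ forces $e=0$, hence $Q=0$ by (\ref{div}), and hence $H=0$.

\section{Configurations of the lowest energy}

The solution (\ref{ansatz}) gives equality in (\ref{bound}) by the definition of $\Gamma$.
In subsections A and B we assume, conversely, that equality holds for a configuration with $N\ne0$.

\subsection{The Absence of Multi-Monopoles}

We apply section IV with $S=\ell$ and $\delta=\ell^{-2}$, and let $\ell\to\infty$.
By (\ref{master}), $\int_0^\ell c\,T_\ell\,d\sigma\to0$.
Since $c$ is positive and continuous, a diagonal argument gives non-merger times $s_\ell\to0$ and $t_\ell\to\infty$, and numbers $\gamma_\ell\to0$, with
\begin{equation}
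T_\ell(s_\ell)\le\gamma_\ell^2,\qquad T_\ell(t_\ell)\le\gamma_\ell^2 .
\end{equation}
At each of these two times, the balls with $|\kappa-1|>\gamma_\ell$ have total weight at most $\gamma_\ell$.
By (b), for large $\ell$ there are exactly $|N|$ other balls.

We follow these $|N|$ balls from $s_\ell$ through their mergers, and call them $U^i_\ell(\sigma)$.
Their weights do not decrease, so at $t_\ell$ they exceed $\gamma_\ell$ and must again be within $\gamma_\ell$ of $1$.
Thus the weights stay in $[1-\gamma_\ell,1+\gamma_\ell]$, and no two of these balls merge with each other.
At a merger the center moves by no more than the increase of the radius.
The center of $U^i_\ell(\sigma)$ is therefore within $2\gamma_\ell\sigma$ of its initial position $x^i_\ell$.

The points $x^i_\ell$ cannot escape to infinity.
Indeed, (\ref{G}) gives $G+|N(U^i_\ell(\sigma))|\ge1-{\rm err}$.
We integrate over $1<\sigma<2$ and use $|\rho_m|\le h$ and $\frac12|D\bm n|^2\le h$, to find
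\begin{equation}
H\bigl(U^i_\ell(2)\bigr)\ge\frac12-o(1).
\end{equation}
Since $h$ is integrable, the $x^i_\ell$ are bounded, and along a subsequence they converge to points $x^i$.
For every $\sigma$, the open balls of radius $\sigma$ about these $|N|$ points are disjoint.
This is possible only if $|N|=1$.

\subsection{The Spherical Symmetry}

We translate $x^1$ to the origin, and denote by $U_r$ the ball of radius $r$ about it.
By (\ref{flux}),
\begin{equation}
\Bigl|N\bigl(U^1_\ell(r)\bigr)+\oint_{\partial U^1_\ell(r)}\Omega\cdot\nu\Bigr|\ge1-{\rm err},
\end{equation}
and the error tends to zero in $L^1_{\rm loc}(dr)$.
For any $V\in L^1(\mathbb R^3)$, the flux of $V$ through $\partial U^1_\ell(r)$ converges in $L^1_{\rm loc}(dr)$ to its flux through $\partial U_r$.
This is clear for continuous $V$ of compact support.
It extends to all $V$ by density, because the $L^1(dr)$ norm of the flux is at most $\|V\|/(1-\gamma_\ell)$.
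Hence, for almost every $r$,
\begin{equation}
\Bigl|N(U_r)+\oint_{\partial U_r}\Omega\cdot\hat x\Bigr|\ge1 .
\label{deg}
\end{equation}

We now apply (\ref{key}) to $U_r$, with $\kappa=1$.
By (\ref{deg}), every term on its right-hand side is nonnegative.
The integral of the left-hand side over $(0,\infty)$ is $H-\Gamma-\mu|Q|=0$.
So all the terms vanish, and equality holds in (\ref{CS}).
The continuous functions $N(U_r)=\pm m$ and $Q(U_r)=\pm\eta$ cannot change sign, and by the reflections we make both signs positive.
Then, almost everywhere,
\begin{equation}
b=\frac{m}{r^2}\hat x,\qquad e=a'\hat x,\qquad B^\perp=pD\bm n,\qquad E^\perp=aD\bm n,\qquad G=f^2 .
\label{first}
\end{equation}
Since $|\oint\Omega\cdot\hat x|\le G=1-m$ and $m>0$, (\ref{deg}) requires $\oint\Omega\cdot\hat x=G$.
Thus the inequality in (\ref{thooft}) is saturated with $\Omega\cdot\hat x=\frac12|D\bm n|^2$.
Writing $D_u=u_jD_j$, this means
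\begin{equation}
D_{\hat x}\bm n=0,\qquad D_{\hat x\times u}\bm n=\bm n\times D_u\bm n\quad\text{for all }u\in\mathbb R^3 .
\label{CR}
\end{equation}
Moreover, (\ref{div}) becomes $2pf^2/r^2=p|D\bm n|^2$, whence
\begin{equation}
|D\bm n|^2=\frac{2f^2}{r^2},\qquad \Omega=\frac{f^2}{r^2}\hat x .
\label{norm}
\end{equation}

To recover the gauge field, we introduce on $\mathbb R^3\setminus\{0\}$ the connection
\begin{equation}
\hat A_j:=A_j+\tau X_j,\qquad \tau(r):=1-\frac1{f(r)},\qquad\text{for which}\quad \hat D_j\bm n=\frac1fD_j\bm n .
\end{equation}
We have $\epsilon_{ijk}D_jX_k=2\Omega_i\bm n-B_i^\perp$ and $\frac12\epsilon_{ijk}X_j\times X_k=\Omega_i\bm n$.
The first identity holds in the sense of distributions, again by mollifying $\bm n$.
The field strength of $\hat A$ is therefore
\begin{equation}
\hat B_i=\bigl[b_i+(2\tau-\tau^2)\Omega_i\bigr]\bm n+(1-\tau)B_i^\perp+\tau'\epsilon_{ijk}\hat x_jX_k .
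\end{equation}
The bracket vanishes by (\ref{first}) and (\ref{norm}), since $2\tau-\tau^2=1-f^{-2}$.
By (\ref{CR}), $\epsilon_{ijk}\hat x_jX_k=D_i\bm n$.
Since $\tau'=-p/f$, the last two terms cancel, and $\hat B=0$.

A connection in $L^2$ on a cube which is flat in the sense of distributions is a pure gauge, with a $W^{1,2}$ gauge transformation that is unique up to a constant \cite[Sec.~3.2]{AK}.
As $\mathbb R^3\setminus\{0\}$ is simply connected, we can pass to a gauge in which $\hat A=0$ on all of it.
In this gauge $\partial_j\bm n=D_j\bm n/f$.
By (\ref{CR}) and (\ref{norm}), $\bm n$ is independent of $r$, and is a Lipschitz map $S^2\to S^2$ which satisfies the Cauchy--Riemann equations and has an isometric differential.
It is therefore holomorphic and a local isometry, that is, a rotation.
A constant gauge transformation makes $\bm n=\hat x$.
Then $A_j=-\tau X_j=(1-f)\,\bm n\times\partial_j\bm n$, and (\ref{first}) gives $E_j=D_j(a\bm n)$.
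This proves (II).

\subsection{The Approach to the Bound}

We first note that $q$ is injective on $[0,1]$.
If $q(\mu)=q(\mu')$, both solutions minimize the energy in the same sector by (I).
They then have the same energy, and coincide by (II).
Appendix A shows that $q$ is continuous on $[0,1)$, with $q(0)=0$ and $q(1)\le\sup_{\mu<1}q(\mu)<2.72$.
Hence $q$ is strictly increasing on $[0,1)$, and injectivity forces $q(1)$ to equal this supremum.

By the reflections we may assume $N,Q\ge0$.
Choose $\mu$ with $Q=Nq(\mu)$, or $\mu=1$ if $Q\ge Nq_*$.
For this $\mu$, the right-hand sides of (\ref{bound}) and (\ref{inf}) both equal
\begin{equation}
NM(\mu)+Q-Nq(\mu).
\label{target}
\end{equation}
We approach this value with two kinds of building blocks.

The first is a truncated dyon.
In (\ref{ansatz}) replace $f$ by $\tilde f=f\zeta(r/R)$, where $0\le\zeta\le1$ is smooth, equals $1$ near $0$, and vanishes for $r\ge R$.
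Take
\begin{equation}
E_j=\frac{\tilde\eta}{r^2}\hat x_j\bm n+aD_j\bm n,\qquad \tilde\eta:=\int_0^r2\tilde f^2a\,dr\le\eta .
\end{equation}
Then $D_jE_j=0$.
As $R\to\infty$, the energy tends to $M(\mu)$ and the electric charge tends to $q(\mu)$ from below.

The second is a dilute cloud of massive gluons with any charge $Q'\ge0$.
Let $T_1,T_2,T_3$ be an orthonormal color basis.
Let $\beta(x)=R^{-3/2}\beta_0(x/R)$, where $\beta_0$ is smooth, radial and supported in the unit ball, with $\int\beta_0^2=Q'$.
Take
\begin{equation}
\bm n=T_3,\qquad A_j=\delta_{j1}\beta\,T_1,\qquad E_j=D_j\bm n+e_j\bm n,
\end{equation}
where $e$ is the Coulomb field with $\nabla\cdot e=\beta^2$.
The constraint holds and the charges are $(0,Q')$.
The fields $B$, $e$ and $D_jE_j$ tend to zero in $L^2$, so $H\to Q'$ as $R\to\infty$.

Outside a ball of radius $R$, each block has $D\bm n=0$ and is an Abelian Coulomb field.
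We place $N$ truncated dyons, and one cloud carrying the rest of the charge $Q$, at mutual distances at least $R'\gg R$.
Outside the balls we add the Abelian fields, that is, we take the tensor product of the $U(1)$ bundles with their connections.
Within distance $2R$ of each center, the Coulomb fields $b'$ and $e'$ of the other blocks are smooth and divergence-free.
There $b'=\nabla\times A'$, with $A',b',e'=O(R'^{-2})$, and we replace the fields of the block by $A_j+A'_j\bm n$ and $E_j+e'_j\bm n$.
On the overlaps the two definitions are gauge equivalent, and the resulting $SO(3)$ bundle over $\mathbb R^3$ is trivial.

The replacement leaves $D\bm n$ unchanged.
It changes $B^\perp$ by $O(R'^{-2})|D\bm n|$, and it changes $D_jE_j$ by $e'_jD_j\bm n-A'_j\,\bm n\times E_j$, which is orthogonal to $\bm n$.
Thus the constraint holds exactly, and the charges add.
The energies add up to a Coulomb interaction and local corrections, all of which vanish as $R'\to\infty$.
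Letting $R'\to\infty$ and then $R\to\infty$, we obtain (\ref{target}).
This proves (\ref{inf}), and the last sentence of (III) follows from (II).

For static magnetic configurations ($E=0$), the infimum remains $M_0|N|$ if the reduction condition $\bm n\times D_jD_j\bm n=0$ of \cite{NMWK} is imposed.
To see this, fix $A$ in a trial configuration and minimize $\int|D\bm n|^2$ over the color fields of charge $N$.
A minimizer exists, because $\int B\cdot D\bm n$ is continuous under weak $L^2$ convergence of $D\bm n$.
Compactly supported variations do not change $N$, so the minimizer obeys the reduction condition, and its energy is no larger than that of the trial configuration.

\section{Conclusion and discussion}

We have obtained the infimum (\ref{inf}) of the energy in every charge sector of the massive $SU(2)$ Yang--Mills theory.
In physical units, every configuration satisfies
\begin{equation}
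H\ \ge\ M_0\,|N|\,\frac{4\pi M_{\mathscr X}}{g^2},\qquad 1.770<M_0<1.790,
\end{equation}
and the constant $M_0$ cannot be increased for any $N\neq0$.

The spherical symmetry assumed in \cite{NMWK,NK} is therefore a consequence of minimizing the energy.
No deformation with the same charges, however large, lowers the energy of the monopole or the dyon.
In particular, nothing is gained by screening with monopole--antimonopole pairs.
For $|N|\ge2$, every configuration lies strictly above the energy of infinitely separated constituents.
This proves, for all charges and all shapes, the absence of binding found numerically for axially symmetric solutions at $\lambda=\infty$ in \cite{KKT}.
A monopole binds at most the electric charge $q_*$.
Beyond this value, the infimum is approached by sending the excess charge to infinity as massive gluons.

For $E=0$, the energy is proportional to the Euclidean action of the three-dimensional theory.
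Our result thus shows that the Yang--Mills monopole and antimonopole are exactly the configurations of least action with nonzero magnetic charge, as a dilute-gas argument of the type of \cite{Polyakov} presupposes.

The result is classical, and it uses the fixed length of the scalar field in an essential way.
If the length could vary, the coefficient $w$ in (\ref{square}) would become $|\bm\phi|^2/v^2-p^2-a^2$, which has no definite sign.
The present argument therefore does not settle the minimality of the 't Hooft--Polyakov monopole for $0<\lambda<\infty$.

\appendix

\section{Existence of the profile functions}

We use the direct method, as was done for the Georgi--Glashow model in \cite{TFS,SW}.
All integrals in the appendices are ordinary integrals over $0<r<\infty$.
For $f\in W^{1,2}(0,\infty)$ define
\begin{equation}
W[f]:=\int dr\left[f'^2+\frac{(1-f^2)^2}{2r^2}+f^2\right],\qquad
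C[f]:=\min_{u(\infty)=1}\int dr\left[r^2u'^2+2f^2u^2\right].
\end{equation}
By Hardy's inequality $\int(1-u)^2\le4\int r^2u'^2$, the second problem is a bounded coercive quadratic problem for $1-u$.
It has a unique minimizer $u_f$, and $0\le u_f\le1$ by truncation.
It follows that
\begin{equation}
0\le C[f]\le2\int f^2,\qquad |C[f_1]-C[f_2]|\le2\int|f_1^2-f_2^2| .
\label{C}
\end{equation}

For $\mu<1$ we minimize
\begin{equation}
\Phi_\mu[f]:=W[f]-\frac{\mu^2}{2}C[f]
=(1-\mu^2)\int f^2+\sup_{0\le u\le1}\int dr\left[f'^2+\frac{(1-f^2)^2}{2r^2}+\mu^2(1-u^2)f^2-\frac{\mu^2}{2}r^2u'^2\right].
\label{Phi}
\end{equation}
Both terms on the right are weakly lower semicontinuous, and the choice $u=1$ shows that $\Phi_\mu$ controls the $W^{1,2}$ norm.
Hence there is a minimizer $f\ge0$, and it has $f(0)=1$.
It is unique among nonnegative functions, because $\Phi_\mu$ is strictly convex as a functional of $f^2$.
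The minimizer $u_f$ depends smoothly on compactly supported variations of $f$, so $\delta C/\delta f=4fu_f^2$.
Therefore $f$ and $a:=\mu u_f$ solve (\ref{ode}).
Integration by parts gives $\int(r^2a'^2+2f^2a^2)=\mu q$, and so
\begin{equation}
q=\mu C[f],\qquad M=W[f]+\frac12\mu q,\qquad \Gamma(\mu)=\min\Phi_\mu\le\min W=M_0 .
\label{relations}
\end{equation}

If $\mu_\ell\to\mu<1$, the minimizers $f_\ell$ are bounded in $W^{1,2}$, and by (\ref{C}) they form a minimizing sequence for $\Phi_\mu$.
By uniqueness they converge weakly to $f$.
Each of the two terms in (\ref{Phi}) must then converge, so $f_\ell\to f$ in $L^2$.
By (\ref{C}) and (\ref{relations}), $q$ is continuous on $[0,1)$.

Next we bound $q$, using the multiplier $r$ as in Lieb's bound on the ionization of atoms \cite{Lieb}.
We multiply the first equation of (\ref{ode}) by $rf$ and integrate.
Using $0<f<1$ and $W\le M\le M_0+q$, we find
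\begin{equation}
\int r(1-a^2)f^2=\frac12-\int rf'^2+\int\frac{mf^2}{r}
\le\frac12+\frac{W[f]}{\sqrt2}\le\frac12+\frac{M_0+q}{\sqrt2}.
\end{equation}
On the other hand, $1-a\ge\int_r^\infty\eta\,ds/s^2\ge\eta/r$ and $(1+a)f^2\ge\eta'$.
The left-hand side is thus at least $\int\eta\eta'=q^2/2$.
Hence $q^2\le1+\sqrt2(M_0+q)$, which with $M_0<1.79$ gives $q<2.715$ for all $\mu<1$.

Finally let $\mu_\ell\to1$.
The energies are bounded by $M_0+2.715$.
By (\ref{ode}), a subsequence converges in $C^2_{\rm loc}(0,\infty)$ to a solution, which has finite energy by Fatou's lemma.
The $W^{1,2}$ bound preserves $f(0)=1$ and $f(\infty)=0$.
The inequality $0\le\mu_\ell-a_\ell(r)\le q(\mu_\ell)/r$ gives $a(\infty)=1$.
This is the solution with $\mu=1$.
Since $\eta_\ell(r)\le q(\mu_\ell)$ for every $r$, its charge satisfies $q(1)\le\sup_{\mu<1}q(\mu)$.

\section{An analytic estimate of the monopole mass}

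We have $M_0=\min W$.
The trial function $f=(1+kr)e^{-kr}$ gives
\begin{equation}
W=\frac k4+\frac{25k}{64}+\frac{5}{4k},\qquad\text{so that}\qquad M_0\le\frac{\sqrt{205}}{8}<1.790 .
\end{equation}

For a lower bound, let $P=r/\sqrt{r^2+k^2}$.
For the minimizer $f$, with $m=1-f^2$, we have $f'^2\ge Pm'-P^2f^2$.
We integrate $Pm'$ by parts and then minimize pointwise over $m$:
\begin{align}
M_0&\ge1+\int dr\left[1-P^2-(P'+1-P^2)\,m+\frac{m^2}{2r^2}\right]\nonumber\\
&\ge1+\int dr\left[1-P^2-\frac{r^2}{2}(P'+1-P^2)^2\right]
=1+\frac{15\pi}{32}k-\frac{k^2}{3}-\frac{\pi}{8}k^3 .
\end{align}
The choice $k=7/8$ gives
\begin{equation}
M_0\ge\frac{143}{192}+\frac{1337\pi}{4096}>1.770 .
\end{equation}
The numerical value $1.787$ of \cite{BM,FOR,KKT}, as well as the value $1.782$ reported in \cite{NMWK}, lies between these bounds.

\end{document}
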